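\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\calclayout

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\mA}{{\mathbb A}}
\newcommand{\mG}{{\mathbb G}}
\newcommand{\mP}{{\mathbb P}}
\newcommand{\sD}{{\mathsf D}}
\newcommand{\sP}{{\mathsf P}}
\newcommand{\sQ}{{\mathsf Q}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}

\title[Singularities of Borel orbit closures]
{On the singularities of Borel orbit closures in arbitrary characteristic}
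\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a spherical variety in characteristic $p>0$. Assume that the
open orbit of a Borel subgroup $B$ is separable and, if $p=2$, that its
isotropy groups have an odd number of components. We show that the
normalization of every $B$-orbit closure in $X$ is $F$-rational, and that
the multiplicity-free orbit closures are normal. There is no condition on
the group or on the embedding, and neither assumption can be omitted. For
spherical varieties in characteristic zero, we also obtain an exact
criterion: the orbit closures that lie above a given one in the weak order
all have rational singularities if and only if the discriminants of the
double edges between them have simple zeros.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a connected reductive group over an algebraically closed field
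$k$ of characteristic $p\geq 0$, and let $X$ be a spherical $G$-variety: a
normal variety in which a Borel subgroup $B$ has an open orbit. Then $B$
has only finitely many orbits \cite{K}. A simple root $\alpha$, with minimal
parabolic subgroup $P_\alpha$, raises a $B$-orbit closure $Y$ if
$P_\alpha Y\neq Y$. This defines an edge from $Y$ to $P_\alpha Y$, and the
edges generate the weak order $\preceq$. An edge is simple (resp.\ double)
if the map $P_\alpha\times^B Y\to P_\alpha Y$ has degree $1$ (resp.\ $2$).
One calls $Y$ multiplicity-free if all edges with source $Y'\succeq Y$ are
simple.

\smallskip

The main theorem of Brion's paper \cite{B1} asserts that, over the complex
numbers, multiplicity-free orbit closures have rational singularities,
under a restriction on the factors of type $G_2$, $F_4$ and $E_8$. Other
orbit closures may fail to be normal. Brion asks whether their
normalizations always have rational singularities, and whether his results
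extend to positive characteristic. He later reported an error in the proof,
found by Zwara, which concerns the orbit closures that contain a $G$-orbit
(\cite{B2} Remark 3). Such orbit closures are common: if $X$ is a cone, they
all contain the vertex.

\smallskip

In \cite{B2}, Brion treats normality and the Cohen-Macaulay property in any
characteristic, for multiplicity-free subvarieties that contain no
$G$-orbit. Recently, Larson \cite{La} proved that multiplicity-free
subvarieties of flag varieties are $F$-rational. For embeddings of reductive
groups, strong $F$-regularity is known by work of Brion, He and Thomsen
\cite{BT}, \cite{HT1}. Other families of orbit closures are studied in
\cite{AP}, \cite{BP} and \cite{HT2}. Tange \cite{T} constructs Frobenius
splittings, compatible with the $G$-orbit closures, for a class of spherical
varieties that includes the symmetric ones in odd characteristic.

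\smallskip

In this paper, we answer Brion's two questions together, for arbitrary
embeddings. Some assumption is needed when $p>0$, since $X$ itself need not
be Cohen-Macaulay. We call $X$ {\sl tame} if the isotropy group in $B$ of a
point of the open $B$-orbit is smooth, and its number of components is not
divisible by $p$. This is automatic if $p=0$; for odd $p$, it just means
that the open $B$-orbit is separable (Lemma \ref{odd}). Section 1 discusses
this notion and introduces a class of finite covers of orbit closures,
suitable for induction.

\smallskip

In Section 2, we filter the coordinate rings of these covers, using the
theory of $B$-modules of Polo, Mathieu and van der Kallen. The key step is a
vanishing result (Lemma \ref{vanish}), where tameness allows us to divide by
the degree of a finite map. It leads to a Frobenius split degeneration
(Proposition \ref{degen}), which extends the degeneration of Popov and
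Grosshans for $G$-varieties.

\smallskip

Our main result is proved in Section 3: {\sl in a tame spherical variety,
the normalization of every $B$-orbit closure is $F$-rational if $p>0$, and
has rational singularities if $p=0$} (Theorem \ref{main}). We argue by
descending induction, as do Seshadri \cite{Se} and Brion, and we follow
Larson in applying that induction to test modules. It shows that the
locus where $F$-rationality fails has a $G$-stable image. We then use the
degeneration to prove that this locus is empty. Neither half of the
tameness assumption can be omitted (Examples 2 and 3).

\smallskip

In Section 4, we turn to the orbit closures themselves. In a tame spherical
variety, the multiplicity-free ones are normal (Theorem \ref{free}). Thus,
Brion's statement holds with no restriction on $G$ or on the $G$-orbits,
and with $F$-rationality as its conclusion if $p>0$. For $p=0$, and for
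toroidal varieties if $p>0$, we determine how far multiplicity-freeness can
be relaxed: {\sl all $Y'\succeq Y$ have rational (resp.\ $F$-rational)
singularities if and only if the discriminant of each double edge above $Y$
has simple zeros} (Theorem \ref{criterion}).

\smallskip

Two questions remain. We do not know whether the latter criterion holds for
non-toroidal varieties when $p>0$. And we have no combinatorial criterion
for normality of an orbit closure that lies below a non-normal one.

\medskip

\noindent
{\sl Notation.} Write $B=TU$, where $T$ is a maximal torus and $U$ is the
unipotent radical. The roots of $U$ are positive; $W$ is the Weyl group and
$\cX$ the character group of $T$. Replacing $G$ by a central extension by a
torus, which does not affect tameness, we assume that $[G,G]$ is simply
connected. Isotropy groups are taken scheme-theoretically.

For $\mu\in\cX$, let $k_\mu$ be the corresponding $B$-module. For dominant
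$\lambda$, let $\nabla(\lambda)$ be the dual Weyl module of highest weight
$\lambda$, let $W_\lambda$ be the stabilizer of $\lambda$ in $W$, and let
$P^\lambda=BW_\lambda B$. The line bundle on $G/P^\lambda$ associated with
$k_{-\lambda}$ is ample; we denote it, and its pull-backs, by $\cL_\lambda$.
An {\sl eigenvector} is an eigenvector of $B$. The normalization of a
variety $Y$ is denoted by $\tilde Y$.

\section{Orbit closures and their covers}

Throughout, $X$ is a spherical variety with open $G$-orbit $\Omega$. A
{\sl color} is a $B$-stable prime divisor that meets $\Omega$, and $X$ is
{\sl toroidal} if no color contains a $G$-orbit.

If a $B$-variety $Y$ has an open orbit $Y^0=By$, then an eigenvector in
$k(Y)$ is determined up to a scalar by its weight. These weights form the
group $\cX(Y)$ of characters that are trivial on $B_y$.
\medskip

\noindent
{\sl Definition.} The orbit $By$ is {\sl tame} if $B_y$ is smooth and the
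order of $\pi_0(B_y)$ is not divisible by $p$. The variety $X$ is {\sl tame}
if $X^0$ is.
\medskip

If $Y^0=By$ is tame, then the unipotent elements of $B_y$ lie in its
identity component, so that $\pi_0(B_y)$ is abelian. If moreover $p>0$, then
\begin{equation}\label{torsion}
\cX/\cX(Y)\ \text{has no $p$-torsion},
\end{equation}
because a smooth group has no non-trivial homomorphism to $\mu_p$.

\begin{lemma}\label{orbits}
If $X$ is tame, then so is every $B$-orbit in $\Omega$. Moreover,
$(P_\alpha)_y$ is smooth for all $y\in\Omega$ and all simple roots $\alpha$,
and its number of components is not divisible by $p$.
\end{lemma}

\begin{proof}
Let $P=P_\alpha$, let $By'$ be the open $B$-orbit in $Py$, and assume that
it is tame. It corresponds to an open orbit of $P_y$ in
$B\backslash P\cong\mP^1$, whose isotropy group $K$ is conjugate to
$B_{y'}$. Since $K$ is smooth and this orbit is smooth and connected, $P_y$
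is smooth and $\pi_0(K)$ maps onto $\pi_0(P_y)$. If $By\neq By'$, then
$P_y/B_y$ is finite and smooth; hence $B_y$ is open in $P_y$, and $By$ is
tame. Any non-open $B$-orbit in $\Omega$ is raised by some simple root, so
we conclude by descending induction on the dimension.
\end{proof}

The complement of an open orbit of a linear algebraic group in $\mP^1$ has
at most two points. So the lemma shows that each edge whose source meets
$\Omega$ is simple or double, and is simple if $p=2$.

\begin{lemma}\label{odd}
If $p\neq 2$ and $B_x$ is smooth for $x\in X^0$, then $X$ is tame.
\end{lemma}

\begin{proof}
We may assume that $p>2$. It suffices to show that $U_x$ is connected; for
this we work with reduced groups. Let $P$ be the stabilizer of $X^0$, with
Levi subgroup $L\supseteq T$. Since $P_x$ acts transitively on $P/B$, its
image in $L$ has central radical and as many positive roots as $L$; so this
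image contains $[L,L]$. Thus, $U_x$ is an extension of $U\cap L$ by
$\Gamma=R_u(P)_x$. Moving $x$ in $X^0$, we may also assume that it is fixed
by the torus $T'=T\cap[L,L]$. Suppose that $\Gamma$ is not connected. By
conjugacy of maximal tori in $T'\Gamma^0$, some $\gamma\neq 1$ in $\Gamma$
centralizes $T'$.

For a color $D$, let $v_D\in k[G]$ be an equation of its pull-back under
$g\mapsto gx$, and let $\omega_D$ be its weight for left translation by $B$.
For right translation, $v_D$ lies in a $G$-module of lowest weight
$-\omega_D$ and is fixed by $\gamma$. Its component $v_D^-$ of that weight
is non-zero, as $v_D(1)\neq 0$. For a simple root $\alpha$, the integer
$\langle\omega_D,\check\alpha\rangle$ counts the zeros of $v_D$ on
$B\backslash P_\alpha$. These zeros are simple, because the orbit map
$P_\alpha\to X$ is smooth, and there are at most two of them. Hence
$\langle\omega_D,\check\alpha\rangle$ is $0$ if $\alpha$ is a root of $L$;
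otherwise it is $1$ or $2$ for some $D$.

Let $(e_\beta)$ be the root vectors of a Chevalley basis, and let $\Psi$ be
the set of roots $\beta$ of $R_u(P)$ such that $e_\beta v_D^-=0$ for all
$D$. For $\beta\in\Psi$, the bracket $[e_\beta,e_{-\beta}]$ kills $v_D^-$,
so $p$ divides every $\langle\omega_D,\check\beta\rangle$. In particular,
$\Psi$ contains no simple root.

Write $\gamma$ as an ordered product of root elements, and let $\beta$ be of
least height among the roots that occur. Then $\beta$ is orthogonal to the
roots of $L$. The component of weight $\beta-\omega_D$ in the equation
$\gamma v_D=v_D$ gives $\beta\in\Psi$. Now we can pass from $\beta$ to any
simple root of $R_u(P)$ in its support by a chain of roots, subtracting one
simple root at a time. If the corresponding structure constants are non-zero
in $k$, then the chain stays in $\Psi$, a contradiction. These constants are
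$\pm1$ or $\pm 2$ outside of type $G_2$, and also in type $G_2$ for a chain
that ends at the short simple root $a$. There remains the case where $a$ is
a root of $L$. Then $\check\beta=\check a+2\check b$, where $b$ is the long
simple root. So $\langle\omega_D,\check\beta\rangle$ is $2$ or $4$ for some
$D$, again a contradiction.
\end{proof}

\noindent
{\sl Example 1.} Tameness depends only on $\Omega$. It holds for symmetric
spaces if $p\neq 2$, because the group $(B\cap\theta(B))^\theta$ is smooth
for any involution $\theta$. In every characteristic, it holds for a
reductive group under left and right multiplication, where $B_x$ is a torus.
It also holds for the spherical products of flag varieties of ${\rm GL}(n)$,
where $B_x$ is the unit group of an algebra.
\medskip

Assume from now on that $X$ is tame.
\medskip

\noindent
{\sl Definition.} A {\sl cover} is a normal $B$-variety $S$ with a finite
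$B$-equivariant morphism to $X$, such that the image $Y$ meets $\Omega$ and
the extension $k(S)/k(Y)$ is separable.
\medskip

A cover has an open orbit $Bs$, and $B_s$ is open in $B_y$, where $y$ is the
image of $s$. Hence $Bs$ is tame, and $S\to\tilde Y$ is the quotient by an
abelian group of order not divisible by $p$.

For a simple root $\alpha$, consider the Stein factorization
$$
P_\alpha\times^B S\buildrel{\pi}\over\longrightarrow S_\alpha\longrightarrow X.
$$
The map $P_\alpha/B_s\to P_\alpha/(P_\alpha)_y$ is smooth by Lemma
\ref{orbits}. So $S_\alpha$ is again a cover, with image $P_\alpha Y$ and
with an action of $P_\alpha$. Since $P_\alpha\times^B S$ is finite over
$P_\alpha\times^B X\cong\mP^1\times X$, the fibers of $\pi$ have dimension
at most $1$. There are three cases.

\noindent
$\bullet$ $\alpha$ raises $Y$. Then $\pi$ is birational.

\noindent
$\bullet$ $P_\alpha Y=Y$, and $S\to S_\alpha$ is the quotient by a
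non-trivial abelian group of order not divisible by $p$.

\noindent
$\bullet$ $S\to S_\alpha$ is an isomorphism. We then say that $\alpha$
{\sl stabilizes} $S$.

For a reduced decomposition $w=s_{\alpha_\ell}\cdots s_{\alpha_1}$, we put
$S_w=(\cdots(S_{\alpha_1})\cdots)_{\alpha_\ell}$. This is the Stein
factorization of $\overline{BwB}\times^B S\to X$. If $w$ is the longest
element of its coset $W_\lambda w$, then $S_w$ is a $P^\lambda$-variety over
$X$. In particular, so is $S$ if it is stabilized by all simple roots
orthogonal to $\lambda$.

We shall reduce to affine varieties in the usual way. By Sumihiro's theorem,
$X$ is a union of $G$-stable open subsets that embed equivariantly into
projective spaces. Over such a subset there is a principal $\mG_m$-bundle,
which is open in the normalized affine cone over the closure. That cone is a
spherical $G\times\mG_m$-variety. Passing to the $\mG_m$-bundle changes
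neither isotropy groups nor the degrees of edges; in particular, the cone is
tame.

Let then $X$ be affine, and let $A=k[X]$. For a normal $B$-variety $S$,
finite over $X$, let $\Lambda(S)$ be the monoid of {\sl dominant} weights of
eigenvectors in $k[S]$.

\begin{lemma}\label{lift}
(i) Any eigenvector in $k[S]$ of dominant weight has a power that comes from
an eigenvector in $A$. The monoid $\Lambda(S)$ is finitely generated and
normal.

\noindent
(ii) Let $\lambda$ be dominant and let $Y\subseteq X$ be a $P^\lambda$-stable
closed subvariety. Then any eigenvector of weight $\lambda$ in $k[\tilde Y]$
comes from an eigenvector in $A$.
\end{lemma}

\begin{proof}
(i) The variety $G\times^B S$ is finite over $G/B\times X$, and the
$\cL_\lambda$ are globally generated. Hence
$\bigoplus_\lambda H^0(G\times^B S,\cL_\lambda)$ is a finite module over
$A\otimes\bigoplus_\lambda H^0(G/B,\cL_\lambda)$, the sums being over
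dominant weights. Taking $G$-invariants, we see that
$\bigoplus_\lambda k[S]^U_\lambda$ is finite over the finitely generated
algebra $A^U$. Thus, $\Lambda(S)$ is finitely generated; it is normal since
$S$ is. An eigenvector $f$ of weight $\lambda$ satisfies a homogeneous
integral equation over $A^U$. Some coefficient, of weight $j\lambda$ with
$j\geq 1$, is non-zero on $S$. It is then proportional to $f^j$.

(ii) Let $f$ be such an eigenvector. By (i), $f^j$ comes from an eigenvector
$g\in A$. Write $f=f_1/f_2$ with eigenvectors $f_i\in k[Y]$ of weights
$\lambda_i$. Since $k[Y]$ is a $P^\lambda$-module, we may multiply both
$f_i$ by a power of $g$ so that $\lambda_i$ is dominant and
$P^{\lambda_i}\subseteq P^\lambda$. Then $f_i$ defines a $G$-invariant
section of the ample line bundle $\cL_{\lambda_i}$ on the closed subvariety
$G\times^{P^{\lambda_i}}Y$ of $G/P^{\lambda_i}\times X$. By Serre vanishing
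and geometric reductivity, $f_i^q$ extends to an invariant section, that is,
to an eigenvector in $A$. Here $q$ is a large power of $p$ if $p>0$, and any
large integer if $p=0$. Using (\ref{torsion}), we obtain
$\lambda_i\in\cX(X)$, whence $\lambda\in\cX(X)$. So $g$ is the $j$-th power
of an eigenvector in $k(X)$. The latter lies in $A$ by normality, and
restricts to a non-zero multiple of $f$.
\end{proof}

\section{Filtrations of coordinate rings}

In this section, $p>0$ and $X$ is affine and tame, with $A=k[X]$. All
modules are rational and of countable dimension.

We first recall some results on $B$-modules. For dominant $\lambda$ and
$w\in W$, put $\sP(-w\lambda)=H^0(\overline{BwP^\lambda}/P^\lambda,\cL_\lambda)$,
and let $\sQ(-w\lambda)$ be the submodule of sections that vanish outside
the open cell. This defines $\sP(\mu)$ and $\sQ(\mu)$ for all $\mu\in\cX$;
both have socle $k_\mu$. The Demazure module $\sD(\mu)=\sP(-\mu)^*$ is
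generated by a vector of weight $\mu$. A {\sl relative Schubert filtration}
is an exhaustive ascending filtration whose quotients are of the form
$\sQ(\mu)$. The following facts are in \cite{vdK1}, \cite{vdK2}.

\noindent
(a) $\Ext^i_B(\sD(\nu),\sQ(\mu))$ is $k$ if $i=0$ and $\nu=\mu$, and is zero
otherwise.

\noindent
(b) A module $M$ has a relative Schubert filtration if and only if
$\Ext^1_B(\sD(\nu),M)=0$ for all $\nu$.

\noindent
(c) $\sP(\mu)$ has a filtration by modules $\sQ(\nu)$ with $\nu\in W\mu$. It
is the injective hull of $k_\mu$ in the category of modules whose weights
are not longer than $\mu$.

Let $2\check\rho$ be the sum of the positive coroots, and define the
{\sl size} of a weight by
$h(\mu)=\max_{w\in W}\langle w\mu,2\check\rho\rangle$. The function $h$ is
convex and subadditive. The weights of $\sP(\mu)$ and $\sD(\mu)$ are in
$W\mu$ or have size less than $h(\mu)$. For a $B$-module $M$, let
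$M_{\leq n}$ be the largest submodule whose weights have size at most $n$,
and let $\gr_n M=M_{\leq n}/M_{\leq n-1}$. By convexity, $M_{\leq n}$ is
stable under any parabolic subgroup $P\supseteq B$ that acts on $M$.

Let $N=N_{\leq n}$. Its weights of size $n$ will be called {\sl extremal}.
We say that $N$ is {\sl saturated} (in degree $n$) if
$\Hom_B(k_\nu,N)=\Ext^1_B(k_\nu,N)=0$ whenever $h(\nu)<n$. Then any
inclusion $N\subseteq N'$ splits, provided that all weights of $N'/N$ have
size less than $n$.

\begin{lemma}\label{modules}
(i) If $n=h(\mu)$, then $\sP(\mu)=(\Ind_T^B k_\mu)_{\leq n}$, and
$\Hom_B(\sD(\mu),M)=(\gr_n M)_\mu$ for any module $M$.

\noindent
(ii) If $M$ has a relative Schubert filtration, then $\gr_n M$ has a
filtration by modules $\sQ(\mu)$ with $h(\mu)=n$, and is saturated.

\noindent
(iii) A morphism of saturated modules of the same degree is surjective
(resp.\ injective) if it is so on the extremal weight spaces.
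\end{lemma}

\begin{proof}
The weights of the kernel of $\sD(\nu)\to k_\nu$ have smaller size than
$\nu$, or are higher elements of $W\nu$. So (a) gives by induction
\begin{equation}\label{ext}
\Ext^i_B(k_\nu,\sQ(\mu))=0\ \text{for all $i$, if $h(\nu)\leq h(\mu)$ and
$\nu\notin W\mu$.}
\end{equation}
Together with (c), this shows that $\sP(\mu)$ is the injective hull of
$k_\mu$ among modules with weights of size at most $n$. Dually, $\sD(\mu)$
is the projective cover. This proves (i). By (\ref{ext}), the quotients of a
relative Schubert filtration can be rearranged by increasing size, and (ii)
follows.

In (iii), injectivity is clear. For surjectivity, note that the kernel $K$
is saturated. Hence $\Ext^1_B(\sD(\nu),K)=0$ if $h(\nu)<n$; this also holds
if $h(\nu)\geq n$, by projectivity. By (b), (ii) and (\ref{ext}), we get
$\Ext^2_B(k_\nu,K)=0$ for $h(\nu)<n$. So the image is saturated. The cokernel
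has no extremal weight; thus it splits off, and must be zero.
\end{proof}

Here is the main use of tameness.

\begin{lemma}\label{vanish}
Let $\lambda$ be dominant and let $S$ be a cover which is a
$P^\lambda$-variety over $X$. Then $H^1(B,k[S]\otimes k_{-\lambda})=0$.
\end{lemma}

\begin{proof}
Let $R=k[S]$. We have to split any extension of $B$-modules
$$
0\to R\to R\oplus kz\to k_\lambda\to 0.
$$
It defines an action of $B$ on the polynomial ring $R[z]$. We claim that
this ring contains a monic eigenvector of positive degree.

For a power $q$ of $p$, the module $E=(R\oplus kz^q)\otimes k_{-q\lambda}$
is an extension of $k$ by $R\otimes k_{-q\lambda}$. Since
$G\times^{P^\lambda}S$ is finite over $G/P^\lambda\times X$, Serre vanishing
gives
$$
R^1\Ind_B^G(R\otimes k_{-q\lambda})=H^1(G\times^{P^\lambda}S,\cL_\lambda^q)=0
$$
for large $q$. Then the map of $G$-modules $\Ind_B^G E\to k$ is surjective.
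By geometric reductivity, there are $m\geq 1$ and an invariant in
${\rm Sym}^m(\Ind_B^G E)$ that maps to $1$. Its image under the evaluation
and multiplication maps is a monic eigenvector in $R[z]$ of degree $mq$.
This proves the claim.

Let $Z\subset S\times\mA^1$ be an irreducible component of the zero set of
this polynomial. It is $B$-stable, and is finite and surjective over $S$.
Its fiber at $s\in S^0$ is an orbit of the smooth group $B_s$. Hence the
degree $d$ of $Z\to S$ divides the order of $\pi_0(B_s)$, and is prime to
$p$. Since $R$ is normal, the trace maps $k[Z]$ to $R$. Now $d^{-1}$ times
the trace yields a $B$-equivariant retraction $R\oplus kz\to R$.
\end{proof}

We say that a cover $S$ is {\sl acyclic} if
$H^1(P_\alpha\times^B S_w,\cO)=0$ for all $\alpha$ and $w$. Clearly, $X$ is
acyclic. We shall see in Section 3 that every cover is.

\begin{proposition}\label{filtration}
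Let $S$ be an acyclic cover. Then $R=k[S]$ has a relative Schubert
filtration. For dominant $\lambda$ and $w\in W$ with representative
$\dot w$, the restriction of functions from $\overline{BwB}\times^B S$ to
$\{\dot w\}\times S$ induces an isomorphism
$$
k[S_w]^U_\lambda\cong(\gr_{h(\lambda)}R)_{w^{-1}\lambda}.
$$
\end{proposition}

\begin{proof}
Let $I_\alpha$ denote derived induction from $B$ to $P_\alpha$. By the
tensor identity, both $H^*(B,M\otimes I_\alpha N)$ and
$H^*(B,I_\alpha M\otimes N)$ are equal to
$H^*(P_\alpha,I_\alpha M\otimes I_\alpha N)$. For a reduced decomposition
$w=s_{\alpha_\ell}\cdots s_{\alpha_1}$, we have
$\sP(-w^{-1}\lambda)=I_{\alpha_1}\cdots I_{\alpha_\ell}k_{-\lambda}$ by
\cite{J} II.14, and $k[S_w]=I_{\alpha_\ell}\cdots I_{\alpha_1}R$ by
acyclicity. Therefore,
$$
\Ext^i_B(\sD(w^{-1}\lambda),R)=H^i(B,R\otimes\sP(-w^{-1}\lambda))
=H^i(B,k[S_w]\otimes k_{-\lambda}).
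$$
Any weight can be written as $w^{-1}\lambda$ with $w$ longest in
$W_\lambda w$. So the first assertion follows from (b) and Lemma
\ref{vanish}. The second one is the case $i=0$, by Lemma \ref{modules} (i):
the generator of $\sD(w^{-1}\lambda)$ is evaluation of sections at
$\dot w^{-1}$.
\end{proof}

For a finitely generated $G$-algebra $A'$, our filtration is that of
Grosshans \cite{G}. He shows that $\gr A'$ is finitely generated and embeds
naturally into $\bigoplus_\lambda (A')^U_\lambda\otimes\nabla(\lambda)$, with
equality if and only if $A'$ has a good filtration. The latter amounts to
the vanishing of $H^1(B,A'\otimes k_{-\lambda})$ for all dominant $\lambda$
(\cite{J} II.4.16). Thus, Lemma \ref{vanish} gives
$\gr A=\bigoplus_{\lambda\in\Lambda(X)}\nabla(\lambda)$.

We shall also use Mathieu's $B$-canonical Frobenius splittings, through the
following properties (\cite{M}, \cite{BK} 4.1). A Schubert variety has such
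a splitting, and so do its rings of sections of linearized line bundles. A
canonical splitting of an algebra maps $B$-submodules to $B$-submodules; it
maps the weight $p\nu$ to the weight $\nu$, and kills the weights not
divisible by $p$. Finally, a canonical splitting of a $B$-scheme $Z$ induces
a splitting of $G\times^B Z$, compatible with all $\overline{BwB}\times^B Z$.

\begin{proposition}\label{degen}
Let $S$ be an acyclic cover and let $R=k[S]$.

\noindent
(i) The algebra $\gr R$ is finite over $\gr A$, and has a $B$-canonical
splitting.

Assume moreover that $S$ is a $P^\lambda$-variety over $X$.

\noindent
(ii) For any eigenvector $f\in R$ of weight $\lambda$, the algebras $\gr R$
and $\bigoplus_{\mu\in\Lambda(S)}\nabla(\mu)$ become isomorphic after
inverting the class of $f$.

\noindent
(iii) The evaluation map
$\Ind_B^G(R\otimes k_{-\lambda})\to R\otimes k_{-\lambda}$ is surjective.
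\end{proposition}

\begin{proof}
(i) Let $w\in W$. A weight $\nu$ of $\gr_n R$ satisfies
$\langle w\nu,2\check\rho\rangle\leq n$, with equality exactly when $\nu$ is
extremal and $w\nu$ is dominant. So the projection of $\gr R$ onto the sum
of these weight spaces is an algebra homomorphism. Its image is the monoid
algebra of $\Lambda(S_w)$, by Proposition \ref{filtration}. By Frobenius
reciprocity and Lemma \ref{modules} (i), we obtain a homomorphism of graded
$B$-algebras
$$
\varphi_w:\gr R\to E_w=\bigoplus_{\mu\in\Lambda(S_w)}\sP(w^{-1}\mu).
$$
The product of the $\varphi_w$ is injective, since its kernel has no
extremal weight. We view $\gr R$ as a subalgebra of $E=\prod_w E_w$.

The algebra $E_w$ is a ring of sections on a Schubert variety. It is a
quotient of $\bigoplus_{\mu\in\Lambda(S_w)}\nabla(\mu)$, and hence is
finitely generated. If an eigenvector of weight $\mu$ in $A$ is non-zero on
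$S_w$, then the summand $\nabla(\mu)$ of $\gr A$ maps onto $\sP(w^{-1}\mu)$.
By Lemma \ref{lift} (i), it follows that $E_w$ is integral over $\gr A$.
Thus, $E$ and $\gr R$ are finite over $\gr A$.

Let $\sigma$ be the canonical splitting of $E$. It divides degrees by $p$,
and kills the degrees prime to $p$. By (\ref{torsion}) and normality of
$S_w$, the $p$-th power map from $k[S_w]^U_\mu$ to $k[S_w]^U_{p\mu}$ is
bijective. So the $B$-module $\sigma(\gr_{pn}R)$, which contains $\gr_n R$,
has the same extremal weight spaces. Since $\gr_n R$ is saturated, it has a
complement in $\sigma(\gr_{pn}R)$. That complement is zero, because the
socle of the degree $n$ part of $E$ has only extremal weights. Hence
$\sigma$ preserves $\gr R$.

(ii) Consider $\varphi_1:\gr R\to E_1=\bigoplus_{\mu\in\Lambda(S)}\nabla(\mu)$.
Let $\Xi$ be the set of $W_\lambda$-conjugates of dominant weights. If $N$
is the degree $n$ part of $\gr R$ or of $E_1$, let $N^\circ$ be its largest
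submodule whose extremal weights lie in $\Xi$. The socle of $N/N^\circ$ has
only extremal weights, so $N^\circ$ is saturated. It contains $N_\nu$ for
every extremal $\nu\in\Xi$, since the extremal weights of $\sD(\nu)$ lie in
$W_\lambda\nu$.

Write such a weight as $\nu=w^{-1}\mu$, with $\mu$ dominant and
$w\in W_\lambda$. Since $S_w=S$, the corresponding weight spaces of $\gr R$
and of $E_1$ are both lines if $\mu\in\Lambda(S)$, and both zero otherwise.
In the former case, let $g\in R$ be an eigenvector of weight $\mu$. The
$B$-module generated by $\dot w^{-1}g$ contains $g$, and
$\varphi_1(g)\neq 0$; hence $\varphi_1(\dot w^{-1}g)\neq 0$. By Lemma
\ref{modules} (iii), $\varphi_1$ induces isomorphisms between the modules
$N^\circ$.

Finally, let $h(\nu)\leq n$ and $h(\nu+\lambda)=n+h(\lambda)$. If
$w(\nu+\lambda)$ is dominant, then
$\langle w\lambda,2\check\rho\rangle=h(\lambda)$, so that $w\in W_\lambda$
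and $\nu+\lambda\in\Xi$. Thus, multiplication by $f$ maps each of the two
algebras into the sum of its modules $N^\circ$. It follows that $f$ kills
the kernel and the cokernel of $\varphi_1$.

(iii) Let $P=P^\lambda$ and $Z=\Spec\gr R$, a $P$-scheme. By (i),
$G\times^B Z$ is split compatibly with $P\times^B Z$. Taking direct images,
$G\times^P Z$ is split compatibly with its fiber $Z$. Moreover,
$G\times^P Z$ is finite over $G/P\times\Spec\gr A$, so $\cL_\lambda$ is
ample on it. Hence the ideal sheaf of the fiber, twisted by $\cL_\lambda$,
has no $H^1$ (\cite{BK} 1.2.8). In other words,
$$
H^1(G/P,{\mathfrak m}\otimes\cL_\lambda\otimes\underline{M})=0
$$
for $M=\gr_n R$, where ${\mathfrak m}$ is the ideal sheaf of the base point
and $\underline{M}$ is the sheaf associated with $M$. Then this vanishing
holds for $M=R$ as well, which implies (iii).
\end{proof}

The next result allows us to replace $X$ by $GY$ when studying an orbit
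closure $Y$. By the reduction of Section 1, it extends to non-affine $X$.

\begin{proposition}\label{boundary}
Every $G$-orbit closure $X'$ in $X$ is normal and tame.
\end{proposition}

\begin{proof}
Let $A'=k[\tilde X']$. By Lemma \ref{lift} (ii), $A^U$ maps onto $(A')^U$;
so the weights of the latter form a face $\Lambda'$ of $\Lambda(X)$. The
composition
$\gr A\to\gr A'\hookrightarrow\bigoplus_{\lambda\in\Lambda'}\nabla(\lambda)$
is then surjective. Hence $A$ maps onto $A'$, so that $X'$ is normal; and
$A'$ has a good filtration.

Choose an eigenvector $f\in A'$ whose weight $\lambda$ is in the relative
interior of $\Lambda'$. Then $X'_f$ is the open orbit $By$. Let
$P=P^\lambda$, with unipotent radical $V$ and Levi quotient $L$. For any
$L$-dominant $\nu$, we have
$$
H^1(B,A'_f\otimes k_{-\nu})=\varinjlim_m H^1(B,A'\otimes k_{-\nu-m\lambda})=0.
$$
Since $k[L]$ has a good filtration, this gives
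$H^1(V,A'_f)=H^1(P,A'_f\otimes k[L])=0$. So $A'_f$ is injective as a module
over the unipotent group $V$, and hence over $V_y$. Evaluation at $y$ splits
off the trivial $V_y$-module. Thus, $V_y$ is trivial.

The description of $\gr A'$ shows that $\dim X'-\dim V$ is the rank of
$\cX(X')$, which is also the codimension of $Uy$ in $By$. Hence $Vy=Uy$, and
$U_y\cong U/V$ is smooth and connected. Finally, the diagonalizable group
$B_y/U_y$ has character group $\cX/\cX(X')$. The latter has no $p$-torsion,
by (\ref{torsion}) and because the group $\cX(X')$ generated by the face
$\Lambda'$ is a direct summand of $\cX(X)$. So $By$ is tame.
\end{proof}

\section{Singularities of normalized orbit closures}

Let us review the notions that we need in characteristic $p>0$; see
\cite{BST}, \cite{DM} and \cite{Sm}. Let $F$ be the Frobenius morphism. A
{\sl Cartier module} is a coherent sheaf $\cM$ with a map
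$\kappa:F_*\cM\to\cM$. On a normal variety $Z$ of dimension $d$, the trace
of $F$ makes the cohomology sheaves $\cH^i$ of the dualizing complex
$\omega_Z^\bullet$ into Cartier modules. The variety is {\sl $F$-injective}
if $\kappa$ is surjective on each of them. The sheaf $\omega_Z=\cH^{-d}$ has
a smallest non-zero Cartier submodule $\tau_Z$, the test module. We put
$$
\cN_Z=\omega_Z/\tau_Z\oplus\bigoplus_{i>-d}\cH^i.
$$
Then $Z$ is {\sl $F$-rational} exactly outside the support of $\cN_Z$.

Both properties are open, and are unaffected by taking the product with
$\mA^1$ or $\mG_m$. Let $t$ be a non-zero-divisor in the maximal ideal of an
excellent local ring $\cO$. If $\cO/t\cO$ is $F$-rational, then so is $\cO$
(\cite{HH} Theorem 4.2). If $\cO/t\cO$ is Frobenius split, then $\cO$ is
$F$-injective (\cite{HMS} Corollary 4.13). By \cite{Sm}, $F$-rational local
rings are pseudo-rational; and a variety in characteristic zero has rational
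singularities if almost all of its reductions are $F$-rational.

\begin{theorem}\label{main}
Let $Y$ be a $B$-orbit closure in a tame spherical variety $X$. Then
$\tilde Y$ is $F$-rational if $p>0$, and has rational singularities if
$p=0$.
\end{theorem}

\begin{proof}
Let first $p>0$. By Section 1 and Proposition \ref{boundary}, we may assume
that $X$ is affine and that $GY=X$. We shall prove that every cover is
acyclic and $F$-rational. We need two lemmas.

\begin{lemma}\label{deform}
Any acyclic cover $S$ is $F$-injective. If $S$ is a $P^\lambda$-variety over
$X$ and $f\in k[S]$ is an eigenvector of weight $\lambda$, then the open
subset $(f\neq 0)$ of $S$ is $F$-rational.
\end{lemma}

\begin{proof}
Let $R=k[S]$ and $\cS=\Spec\bigoplus_{n\geq 0}R_{\leq n}t^n$. This is a
variety by Proposition \ref{degen} (i). Its divisor $(t=0)$ is $\Spec\gr R$,
with complement $S\times\mG_m$. Since $\gr R$ is split, $\cS$ is
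$F$-injective along that divisor. But any non-empty closed $\mG_m$-stable
subset of $\cS$ meets $(t=0)$. So $\cS$ and $S$ are $F$-injective.

The algebra $\bigoplus_{\mu\in\Lambda(S)}\nabla(\mu)$ is a direct summand of
$k[\Lambda(S)]\otimes k[G/U]$. As $\Lambda(S)$ is normal, it is strongly
$F$-regular and hence $F$-rational, see \cite{Ha} \S 3. By Proposition
\ref{degen} (ii), $\cS$ is $F$-rational at those points of $(t=0)$ where the
class of $f$ does not vanish. Let $J\subseteq R$ be the ideal of the
non-$F$-rational locus. The closure of $V(J)\times\mG_m$ in $\cS$ avoids
these points, so that $f^m\in J+R_{\leq mh(\lambda)-1}$ for some $m$. The
second summand does not have the weight $m\lambda$, and $J$ is $T$-stable.
Thus, $f^m\in J$.
\end{proof}

\begin{lemma}\label{step}
Let $S$ be a cover and $\alpha$ a simple root that does not stabilize it.
Let $Z=P_\alpha\times^B S$, with its map $\pi$ to $S_\alpha$. If $S_\alpha$
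is $F$-rational, then $R\pi_*\cO_Z=\cO_{S_\alpha}$ and $R\pi_*\cN_Z=0$.
\end{lemma}

\begin{proof}
Recall that $R^i\pi_*$ vanishes for $i\geq 2$. Over the open
$P_\alpha$-orbit of $S_\alpha$, the map $\pi$ is a homogeneous fibration
with smooth structure group. Its fiber is therefore normal; it is also
connected, with a dense orbit of a linear algebraic group. So this fiber is
a point or $\mP^1$, and $Z$ is smooth over that orbit. Hence there is a
non-zero $c\in k[S_\alpha]$ such that $c\,\omega_Z\subseteq\tau_Z$. By
minimality of $\tau_Z$, the maps $m\mapsto\kappa^e(cm)$ define a surjection
\begin{equation}\label{test}
\bigoplus_{e=0}^{e_0}F^e_*\omega_Z\to\tau_Z
\end{equation}
for large $e_0$.

Assume first that $\pi$ is birational. If $R^1\pi_*\cO_Z\neq 0$, localize
$S_\alpha$ at a generic point of its support. We get a local ring
$(\cO,{\mathfrak m})$ of dimension $r\geq 2$, with closed fiber $E$. If
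$r=2$, this contradicts pseudo-rationality (\cite{LT} \S 2). If $r\geq 3$,
consider the exact sequence
$$
H^1_E(\cO_Z)\to H^0_{\mathfrak m}(R^1\pi_*\cO_Z)\to H^2_{\mathfrak m}(\cO).
$$
The left term vanishes because $Z$ is normal and $E$ has codimension at
least $2$; the right term vanishes because $\cO$ is Cohen-Macaulay. This is
again a contradiction. So $R\pi_*\cO_Z=\cO_{S_\alpha}$.

By duality, $R\pi_*\omega_Z^\bullet=\omega_{S_\alpha}^\bullet$. The
hypercohomology spectral sequence has only two columns. Thus,
$R\pi_*\omega_Z=\omega_{S_\alpha}$, and $R\pi_*$ kills the other $\cH^i$. By
(\ref{test}), we get $R^1\pi_*\tau_Z=0$. Moreover, $\pi_*\tau_Z$ is a
non-zero Cartier submodule of $\omega_{S_\alpha}$, and hence is equal to it.
Therefore $R\pi_*\cN_Z=0$.

Assume next that $S_\alpha=S/\Gamma$, where $\Gamma$ is abelian of order
prime to $p$. Then $Z/\Gamma=\mP^1\times S_\alpha$, and we view all sheaves
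on this quotient. The eigensheaves of $\Gamma$ in $\cO_Z$ are reflexive of
rank one, so they have the form $\cO(j)\boxtimes\cA$. Since the general
fiber of $\pi$ is $\mP^1$, we must have $j=-1$ for each non-trivial
character. Thus, $R\pi_*\cO_Z=\cO_{S_\alpha}$.

Denote by a prime the sum of the non-trivial eigensheaves. The projection
onto $\Gamma$-invariants has coefficients in the prime field, so it commutes
with $\kappa$. The invariant part of $\omega_Z^\bullet$ is the dualizing
complex of the $F$-rational variety $\mP^1\times S_\alpha$, and that of
$\tau_Z$ is a non-zero Cartier submodule. Hence $\cN_Z=\cN_Z'$. By duality,
$R\pi_*$ kills $(\omega_Z^\bullet)'$, and therefore each $(\cH^i)'$. Now
$\pi_*\tau_Z'=0$ since $\tau_Z'\subseteq\omega_Z'$, and
$R^1\pi_*\tau_Z'=0$ by (\ref{test}). So $R\pi_*\cN_Z=0$ again.
\end{proof}

We now argue by induction on the codimension of the image of a cover $S$,
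and then on the degree of $S$ over its image. Each $S_w$ different from $S$
comes earlier in this order, and so is acyclic and $F$-rational. By Lemma
\ref{step}, $S$ is acyclic. Hence it is $F$-injective, by Lemma
\ref{deform}.

Let $\Sigma\subseteq X$ be the image of the non-$F$-rational locus of $S$.
If $\alpha$ stabilizes $S$, then $\Sigma$ is $P_\alpha$-stable. Otherwise,
let $\cN_\alpha$ be the direct image of $\cN_{P_\alpha\times^B S}$ on
$P_\alpha\times^B X\cong\mP^1\times X$; its support is
$P_\alpha\times^B\Sigma$. By Lemma \ref{step}, its derived direct image on
$X$ is zero. By the resolution of the diagonal of $\mP^1$, any coherent
sheaf with this property is the external product of $\cO(-1)$ with a sheaf
on $X$:
\begin{equation}\label{minus}
\cN_\alpha\cong\cO(-1)\boxtimes\cM_\alpha.
\end{equation}
So $\Sigma$ is again $P_\alpha$-stable. It follows that $\Sigma$ is
$G$-stable.

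Suppose that $\Sigma$ is not empty, and let $O$ be the open $B$-orbit of one
of its components. The ideal of $\Sigma-O$ in $k[\Sigma]$ contains an
eigenvector, and a power of it extends to an eigenvector $f\in A$ by
geometric reductivity. Then $\Sigma\cap X_f=O$. Let $\lambda$ be the weight
of $f$; note that $P^\lambda$ preserves $X_f$ and $O$. By Lemma
\ref{deform}, $S$ is not a $P^\lambda$-variety over $X$. So some simple root
$\alpha$, orthogonal to $\lambda$, does not stabilize $S$.

Let $\cN$ be the restriction of $\cN_\alpha$ to $\mP^1\times X_f$. Since $S$
is $F$-injective, $\kappa$ is surjective on $\cN$. Hence the annihilator of
$\cN$ is a radical ideal: if $a^p\cN=0$, then $a\cN=\kappa(F_*(a^p\cN))=0$.
So $\cN$ is a Cartier module on the smooth variety
$$
M=\mP^1\times O\cong P_\alpha\times^B O,
$$
which is a single orbit of $P_\alpha$.

Let $\cM$ be the quotient of $\cN$ by its largest Cartier submodule on which
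$\kappa$ is nilpotent. It is non-zero, as $\kappa$ is surjective. By
homogeneity, it is locally free, say of rank $r\geq 1$. The map adjoint to
$\kappa$,
$$
\cM\to F^!\cM=F^*\cM\otimes\omega_M^{1-p},
$$
is injective, because its kernel is a submodule killed by $\kappa$. By
homogeneity again, it is an isomorphism. So the degree $e$ of $\cM$ on a
line $\mP^1\times\{x\}$ satisfies $e=pe+2(p-1)r$, that is, $e=-2r$. But on
that line, $\cM$ is a quotient of a sum of copies of $\cO(-1)$ by
(\ref{minus}), whence $e\geq -r$. This contradiction shows that $S$ is
$F$-rational.

Finally, let $p=0$. The varieties $X$, $Y$, $\tilde Y$, the actions and a
point $x\in X^0$ are defined over a finitely generated subring of $k$. After
localizing that ring, we may assume the following on all geometric fibers:
$X$ and $\tilde Y$ are normal varieties, $\tilde Y\to Y$ is finite and
birational, $Bx$ is open, and $B_x$ is smooth with a constant number of
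components, invertible in the ring. Then the reductions of $X$ are tame, and
those of $\tilde Y$ are $F$-rational. So $\tilde Y$ has rational
singularities.
\end{proof}

Since all covers are acyclic, Propositions \ref{filtration} and \ref{degen}
hold for all of them. Here is another consequence.

\begin{corollary}
Let $X$ be a projective tame spherical variety, $Y$ a $B$-orbit closure and
$\cL$ an ample line bundle on $X$. Then $H^i(\tilde Y,\cL^n)=0$ if $i\geq 1$
and $n\geq 0$, and also if $i<\dim Y$ and $n<0$.
\end{corollary}

\begin{proof}
The ring $\bigoplus_{n\geq 0}H^0(X,\cL^n)$ defines a tame spherical
$G\times\mG_m$-variety, and $\bigoplus_{n\geq 0}H^0(\tilde Y,\cL^n)$ defines
the normalization of the cone over $Y$. By Theorem \ref{main}, the latter
ring is Cohen-Macaulay and its top local cohomology lies in negative
degrees. This is the assertion.
\end{proof}

Without tameness, Theorem \ref{main} can fail even for $Y=X$.
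\medskip

\noindent
{\sl Example 2.} Let $p>0$ and $n\geq 3$, and let $X\subset\mA^{2n}$ be the
hypersurface $\sum_{i=1}^n x_iy_i^p=0$. The group ${\rm GL}(n)\times\mG_m$
acts on $y$ by the standard representation, and on $x$ by the Frobenius
twist of its dual and by scaling. Then $X$ is a bicone over an unseparated
flag variety, so it has an open $B$-orbit. It is normal, since its singular
locus $(y=0)$ has codimension $n-1$. By Fedder's criterion \cite{Fe}, $X$ is
not $F$-injective, and hence not $F$-rational. Thus, separability of $X^0$
cannot be omitted. (For $n=2$, this is Brion's example of a non-normal
$G$-orbit closure, reported in \cite{T}.)
\medskip

\noindent
{\sl Example 3.} Let $p=2$ and $n\geq 3$, and let $X$ be the symmetric
square of $\mP^n$, under ${\rm GL}(n+1)$. The quotient map from the tame
variety $\mP^n\times\mP^n$ is \'etale outside the diagonal, so $X^0$ is
separable. But $X$ has depth $n+2<2n$ at the points of the diagonal, by
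\cite{ES}. Thus, the condition on components cannot be omitted for $p=2$.

\section{Normal orbit closures}

By Theorem \ref{main}, an orbit closure in a tame spherical variety has
rational (resp.\ $F$-rational) singularities as soon as it is normal. We
consider first the case where there are no double edges.

\begin{theorem}\label{free}
Any multiplicity-free $B$-orbit closure $Y$ in a tame spherical variety $X$
is normal. Hence it is $F$-rational if $p>0$, and has rational singularities
if $p=0$.
\end{theorem}

\begin{proof}
The degrees of the finitely many edges above $Y$ are preserved by almost all
reductions, so we may assume that $p>0$. We may also assume that $X$ is
affine and that $GY=X$. Let $S=\tilde Y$ and $R=k[S]$. Since all edges above
$Y$ are simple, $S_w$ is the normalization of $\overline{BwY}$ for every
$w$.

Write an extremal weight of $\gr_n R$ as $w^{-1}\lambda$, with $\lambda$
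dominant and $w$ longest in $W_\lambda w$. Then $\overline{BwY}$ is
$P^\lambda$-stable, so $A^U_\lambda$ maps onto $k[S_w]^U_\lambda$ by Lemma
\ref{lift} (ii). By Proposition \ref{filtration}, the map
$\gr_n A\to\gr_n R$ is therefore surjective on extremal weight spaces. By
Lemma \ref{modules}, it is surjective. Hence $A$ maps onto $R$, that is,
$Y=\tilde Y$.
\end{proof}

For arbitrary orbit closures, normality can be tested one simple root at a
time. Let $\pi_{Y,\alpha}:P_\alpha\times^B Y\to P_\alpha Y$ be the natural
map.

\begin{proposition}\label{onestep}
Let $Y$ be a $B$-orbit closure in a tame spherical variety $X$. Assume that
$p=0$ or that $GY$ is toroidal. Then $Y$ is normal if and only if the sheaf
of algebras $(\pi_{Y,\alpha})_*\cO_{P_\alpha\times^B Y}$ is normal for every
$\alpha$ that raises $Y$.
\end{proposition}

\begin{proof}
The condition is clearly necessary. For the converse, note that $GY$ is
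normal and tame; so we may assume that $GY=X\neq Y$. Passing to a
$\mG_m$-bundle, we may also assume that $X$ is open in an affine spherical
variety $\hat X$. Let $\cC=\cO_{\tilde Y}/\cO_Y$, viewed as a sheaf on $X$.

Let $\alpha$ raise $Y$. On $\mP^1\times X$, we have an exact sequence
$$
0\to\cO_{P_\alpha\times^B Y}\to\cO_{P_\alpha\times^B\tilde Y}\to
P_\alpha\times^B\cC\to 0.
$$
The first two terms have the same direct image on $X$, by assumption. They
have no higher direct images: the first is a quotient of
$\cO_{\mP^1\times X}$, and for the second we use acyclicity (and reduction
to positive characteristic if $p=0$). As in (\ref{minus}), it follows that
\begin{equation}\label{conductor}
P_\alpha\times^B\cC\cong\cO(-1)\boxtimes\cM_\alpha
\end{equation}
for some sheaf $\cM_\alpha$ on $X$. If $\alpha$ does not raise $Y$, then
$\cC$ is $P_\alpha$-linearized. Thus, the support of $\cC$ is $G$-stable.
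Since $Y$ is contained in a color, this settles the toroidal case.

Let now $p=0$. Choose $\theta\in\cX$ such that
$\langle\theta,\check\alpha\rangle$ is $1$ if $\alpha$ raises $Y$, and $0$
otherwise. Then $P^\theta$ is the stabilizer of $Y$. Let
$C=H^0(X,\cC)\otimes k_{-\theta}$. By (\ref{conductor}), the evaluation map
$\Ind_B^{P_\alpha}C\to C$ is an isomorphism for every simple root $\alpha$.
As $\Ind_B^G$ is a composition of such functors, $C$ is a $G$-module.

Let $R$ be the coordinate ring of the normalized closure of $Y$ in $\hat X$,
and consider the maps
$$
\Ind_B^G(R\otimes k_{-\theta})\to R\otimes k_{-\theta}\to C.
$$
The first is a map of finite $k[\hat X]$-modules, whose formation commutes
with almost all reductions. So it is surjective, by Proposition \ref{degen}
(iii). If $\cC\neq 0$, then the composition is non-zero. It is
$G$-equivariant, being a $B$-equivariant map of $G$-modules. By complete
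reducibility, it is non-zero on some highest weight vector, say of weight
$\nu$. This gives an eigenvector in $R$ of weight $\lambda=\nu+\theta$ that
does not come from $k[\hat X]$. But $\lambda$ is dominant and
$P^\lambda\subseteq P^\theta$, which contradicts Lemma \ref{lift} (ii).
\end{proof}

Consider a double edge of label $\alpha$, from $Y$ to $Y_1=P_\alpha Y$;
recall that $p\neq 2$ in this case. Let $z$ be a coordinate on the affine
line $P_\alpha/B-\{B/B\}$. The fiber of $\pi_{Y,\alpha}$ at a general point
of $Y_1$ consists of two points of this line, with coordinates $z_1$ and
$z_2$.
\medskip

\noindent
{\sl Definition.} The {\sl discriminant} of the double edge is the rational
function $\delta=(z_1-z_2)^2$ on $\tilde Y_1$. Up to a scalar, it is the
unique eigenvector of weight $-2\alpha$ in $k(Y_1)$. It has {\sl simple
zeros} if its order along each prime divisor of $\tilde Y_1$ is at most $1$.

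\begin{theorem}\label{criterion}
Let $Y$ be a $B$-orbit closure in a tame spherical variety. Assume that
$p=0$ or that $GY$ is toroidal. Then the following conditions are
equivalent:

\noindent
(i) Every $Y'\succeq Y$ has rational singularities (is $F$-rational, if
$p>0$).

\noindent
(ii) Every $Y'\succeq Y$ is non-singular in codimension $1$.

\noindent
(iii) The discriminant of every double edge with source $Y'\succeq Y$ has
simple zeros.
\end{theorem}

\begin{proof}
Each condition is inherited by the orbit closures above $Y$. By descending
induction, we may therefore assume that all three hold for every
$Y'\succ Y$. Clearly, (i) implies (ii).

Let $\alpha$ raise $Y$ to $Y_1$, and let $\pi=\pi_{Y,\alpha}$, of degree
$d$. Then $Z=P_\alpha\times^B Y$ is a prime divisor in the normal variety
$\mP^1\times Y_1$. So its ideal sheaf is $\cO(-d)\boxtimes\cA$, with $\cA$
reflexive of rank one. This gives an exact sequence
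$$
0\to\cO_{Y_1}\to\pi_*\cO_Z\to H^1(\mP^1,\cO(-d))\otimes\cA\to 0.
$$
If $d=1$, then $\pi_*\cO_Z=\cO_{Y_1}$ is normal. If $d=2$, then
$\pi_*\cO_Z$ is reflexive, so its normality can be checked at the generic
points of the prime divisors $D$ of $Y_1$. There is no condition at $D=Y$,
because $\pi$ is finite and \'etale over $P_\alpha Y^0$. If $D\neq Y$, then
the fiber at the generic point of $D$ avoids $B/B$. Hence $\pi$ is finite
there, and $Z$ is defined by a monic quadratic polynomial in $z$. The stalk
of $\pi_*\cO_Z$ is then $\cO_{Y_1,D}[\sqrt\delta]$, which is normal if and
only if $\delta$ has order at most $1$ along $D$.

If $Y$ is non-singular in codimension $1$, then so is $Z$, and these stalks
are normal. Thus, (ii) implies (iii). If (iii) holds, then $\pi_*\cO_Z$ is
normal for every $\alpha$ that raises $Y$. So $Y$ is normal by Proposition
\ref{onestep}, and (i) follows from Theorem \ref{main}.
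\end{proof}

Multiplicity-freeness is the case where (iii) is vacuous. In general, (iii)
cannot be read off the graph of the weak order, as the next example shows.
\medskip

\noindent
{\sl Example 4.} Let $p=0$, let $m$ be odd, and let $X_m\subset\mA^4$ be the
hypersurface $b^2-ac=t^m$. The group ${\rm SL}(2)$ acts on the binary
quadratic form $(a,b,c)$, and $\mG_m$ acts with weights $(m,m,m,2)$. The
$X_m$ are embeddings of one spherical homogeneous space, and they have the
same graph. The divisor $Y=(a=0)$ is joined to $X_m$ by a double edge, with
discriminant $t^m/a^2$. Accordingly, $Y\cong\mA^1\times(b^2=t^m)$ is smooth
for $m=1$, and is not normal for $m\geq 3$.
\medskip

\noindent
{\sl Example 5.} Let $p=0$ and let $X$ be the space of symmetric $n\times n$
matrices, with leading principal minors $d_0=1,d_1,\ldots,d_n$. For
$1\leq i<n$, the edge from $(d_i=0)$ to $X$ is double, with discriminant
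$d_{i-1}d_{i+1}/d_i^2$. Its zeros are simple, so $(d_i=0)$ has rational
singularities. If $n\geq 5$, the edge from $(d_1=d_3=0)$ to $(d_1=0)$ is
double as well. Its discriminant is the restriction of $d_2d_4/d_3^2$, which
has a double zero because $d_2=-a_{12}^2$ on $(d_1=0)$. This accounts for
the non-normal orbit closure of symmetric matrices found in \cite{B1}.

\end{document}
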